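\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{HYPOTHESIS}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sw}{\mathcal{S}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\hf}{\tfrac12}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tp}[1]{\prescript{t}{}{#1}}
\DeclareMathOperator{\GL}{GL}
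\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{Vol}

\begin{document}

\title{Square roots of standard $p$-adic $L$-functions for unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct square roots of the standard $p$-adic $L$-functions of unitary groups along the central critical locus, in every rank and every signature. They are attached to tempered automorphic representations of totally definite unitary groups. At $p$ we only impose the Panchishkin condition, and the ramification is arbitrary. The main idea is that the equal rank theta lift is $p$-adically bounded on $P$-ordinary forms of all weights and all levels at $p$, and that it multiplies a natural bilinear form by the central $L$-value times the Euler factor of Coates and Perrin-Riou. Together with multiplicity one, this gives a measure on the anticyclotomic $\ZZ_p^d$-extension whose square interpolates central values. In signature $(n,0)$ there is no condition at $p$, and the square root is an endomorphism of completed cohomology.
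\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

In \cite{EHLS}, Eischen, Harris, Li and Skinner used the doubling method to attach a $p$-adic $L$-function to an ordinary Hida family on a unitary group in $n$ variables. Marcil \cite{Mar24} extended their construction to families that are ordinary only with respect to a parabolic subgroup $P$, and so may be deeply ramified at $p$. His theorem assumes five conjectures of $P$-ordinary Hida theory, a Gorenstein property, multiplicity one and a condition on supercuspidal supports.

These functions are expected to be \emph{squares} on the locus where they interpolate central values of conjugate self-dual $L$-functions. Indeed, the corresponding Selmer groups carry an alternating pairing, as the Tate--Shafarevich group of an elliptic curve does. The square root is the more basic object. For $n=2$ it is the square root, and not the $p$-adic $L$-function, that is linear in Heegner classes.

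The question of interpolating square roots goes back to Koblitz \cite{Kob86}. For $n=1$, results were obtained by Sofer \cite{Sof96} from the formula of Rodriguez Villegas and Zagier \cite{RZ93}, see also \cite{Yan97}. For $n=2$ and modular forms, the square roots are those of Bertolini--Darmon \cite{BD96,CH18} in signature $(1,1)$ and of Bertolini--Darmon--Prasanna \cite{BDP13,Hsi14} in signature $(2,0)$. They come from Waldspurger's toric period. Other period formulas give square roots for triple products \cite{HT01} and for Rankin--Selberg products on $\U(n)\times\U(n+1)$ \cite{Har21,LiuY23,HY23,HHY25}. For the standard $L$-function in higher rank, the closest result we know is Graham's interpolation of Friedberg--Jacquet periods \cite{Gra24}. It concerns even rank and representations distinguished by those periods.

In this article, we construct square roots in every rank and every signature, with no such symmetry imposed on the representation. We do not interpolate an Eisenstein series. We interpolate the theta lift from a definite unitary group $G$ to a unitary group $H$ in the same number of variables. Harris, Li and Skinner proposed in \cite{HLS05} to study the Rallis inner product formula $p$-adically. That formula is Hermitian, so it only gives the complex absolute value of the lift, which says nothing about $p$-adic squares. We combine it with the involution of M{\oe}glin--Vign\'eras--Waldspurger to obtain a \emph{bilinear} formula. At a split place the involution acts through a Fourier transform, and the Godement--Jacquet functional equation then produces the expected Euler factor at $p$, whatever the ramification.

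\subsubsection*{Structure of this paper.}
In Part \ref{part:one}, we define $P$-ordinary vectors and recall the Weil representation and the Rallis inner product formula. We also introduce the involution.

In Part \ref{part:two}, we compute the local integrals at split places, at $p$ and at $\infty$. We deduce the bilinear formula, Proposition \ref{prop:bilinear}.

In Part \ref{part:three}, we show that the theta functional at an ordinary CM point is a $p$-adic measure. We then prove that the theta lift is bounded, and we deduce the main theorems in Section \ref{sec:main}.

\subsubsection*{Main results.}
Let $\KK/F$ be a CM extension, and let $p$ be an odd prime, unramified in $\KK$, such that all places of $F$ above $p$ split. Let $\pi$ be a tempered automorphic representation of a totally definite unitary group $G$ in $n$ variables. Let $L(s,\Pi)$ be its standard $L$-function, twisted so as to be conjugate symplectic. The infinity type of $\Pi$ determines a signature $(a,b)$. A $P$-ordinary refinement at a place $w\mid p$ is a representation $\Pi_w^a\boxtimes\Pi_w^b$ of $\GL_a\times\GL_b$, see Definition \ref{def:ord}. Put
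\[
 E_p(\Pi)=\prod_{w\in\Sigma_p}\frac{\gamma(\hf,\Pi_w^a,\psi_w)}{\gamma(\hf,\Pi_w^b,\psi_w)}\,,
\]
where $\Sigma_p$ contains one place of $\KK$ above each $p$-adic place of $F$. This is the modified Euler factor of \cite{EHLS,Mar24} at the center. Below, $\Omega$ and $\Omega_p$ are complex and $p$-adic CM periods, and $[f,f']=\int f(g)f'(\bar g)\,dg$. Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} say the following.

\begin{theorem*}
\leavevmode
\begin{enumerate}
\item[(A)] Let $H$ have signature $(a,b)$. A normalization $\Theta$ of the theta lift from $G$ to $H$ is $p$-adically bounded on the span of all $P$-ordinary vectors of a given tame level. On the $P$-ordinary vectors of a representation $\pi$ of weight $\nu$,
\[
 [\Theta f,\Theta f']=\Bigl(\frac{\Omega_p}{\Omega}\Bigr)^{2|\nu|}D(\nu)\,L_\infty(\hf,\Pi)\,E_p(\Pi)\,\gamma_S(\Pi)\,L^{S,p}(\hf,\Pi)\,[Zf,f']\,.
\]
Here $D(\nu)$ is a ratio of dimensions, $\gamma_S(\Pi)$ is a product of tame $\gamma$-factors, and $Z$ is the local operator \eqref{eq:Z}.

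\item[(B)] Suppose that $\pi$ is $P$-ordinary with root number $+1$, and assume multiplicity one (Hypothesis \ref{hyp:mult}). Let $\Gamma\cong\ZZ_p^{[F:\QQ]}$ be the anticyclotomic Galois group. There are $\mu_\pi\in\OO_{\CC_p}[[\Gamma]]$ and $\Omega_\pi\in\CC^\times$ such that, for all critical characters $\chi$ of $\Gamma$, of any weight $k$ and any conductor,
\[
 \Bigl(\int_\Gamma\widehat\chi\,d\mu_\pi\Bigr)^{2}
 =\Bigl(\frac{\Omega_p}{\Omega}\Bigr)^{2k}L_\infty(\hf,\Pi\otimes\chi)\,E_p(\Pi\otimes\chi)\,\frac{L^p(\hf,\Pi\otimes\chi)}{\Omega_\pi}\,.
\]

\item[(C)] In signature $(n,0)$, with $H=G$, the map $\Theta$ is a bounded $G(F\otimes\QQ_p)$-equivariant endomorphism of the completed cohomology of $G$. On classical eigenspaces of multiplicity one it acts by a square root of the modified central value. These square roots vary analytically in any $p$-adic family, with no assumption on slopes or types at $p$.
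\end{enumerate}
\end{theorem*}

\subsubsection*{Additional comments.}
The proofs use no Hida theory, no Gorenstein property and no hypothesis on supercuspidal supports. Theorem (A) and the first assertion of (C) do not use multiplicity one either.

The $p$-adic study of CM theta functions is not new, see Finis \cite{Fin06} and Bannai--Kobayashi \cite{BK10}. Proposition \ref{prop:measure} is a version of their integrality results, which we derive from Katz \cite{Kat78}. Theta lifts of Hida families are studied by Lee \cite{Lee24} for $\U(1)\times\U(2)$, and test functions at $p$ for such lifts by Z.~Liu \cite{LiuZ25}. Beuzart-Plessis and Dimitrakopoulou have announced $p$-adic $L$-functions for Fourier--Jacobi periods on $\U(n)\times\U(n)$, built from Mumford's theta functions; see the introduction of \cite{LiuD26}. The link between the split theta correspondence and Godement--Jacquet integrals is classical, see \cite{Min08}.

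Our results have the following limits. A regular algebraic conjugate self-dual cuspidal representation of $\GL_n$ comes from a totally definite unitary group if $n$ is odd, if $4\mid n[F:\QQ]$, or if it is square-integrable at a finite non-split place. It need not do so otherwise. In particular, the original setting of \cite{BDP13} is not covered. We do not compute the constant $\Omega_\pi$, and we do not address non-vanishing. Finally, in (A) and (C) the factor at ramified non-split places is left as a local integral. No such factor remains in (B).

\part{Theta lifts of $P$-ordinary forms.}\label{part:one}

\section{Notation and conventions.}

\subsection{CM types and local places.}
Let $\KK$ be a CM field with maximal totally real subfield $F$, and write $\AA$ for the adeles of $F$. Fix an odd prime $p$.

\begin{hypothesis}
The prime $p$ is unramified in $\KK$, and every place of $F$ above $p$ splits in $\KK$.
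\end{hypothesis}

We fix an isomorphism $\CC\cong\CC_p$ and use it without comment. Thus $|\cdot|_p$ is an absolute value on $\CC$. Fix a set $\Sigma_p$ containing one place of $\KK$ above each place of $F$ above $p$. Let $\Sigma$ be the CM type of embeddings $\sigma$ that induce some $w\in\Sigma_p$. We then write $\sigma\mid w$ and extend $\sigma$ to $\KK_w$. We identify $\Sigma$ with the set of real places of $F$, and put $F_p=F\otimes\QQ_p$ and $\OO_p=\OO_F\otimes\ZZ_p$.

Fix $\delta\in\KK^\times$, a unit at $p$, with $\bar\delta=-\delta$ and $\operatorname{Im}\sigma(\delta)>0$ for $\sigma\in\Sigma$. Let $\psi$ be the character of $\AA/F$ equal to $e^{2\pi it}$ at each real place. If $v=w\bar w$ splits, put $\psi_w(t)=\psi_v(\delta t)$ on $\KK_w=F_v$. All $\gamma$-factors at $w$ are taken with respect to $\psi_w$. For $w\mid p$, its conductor is $\OO_w$, and we put $q_w=\#\OO_w/p\OO_w$.

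Fix a unitary Hecke character $\xi$ of $\KK$ extending the quadratic character of $\KK/F$. At $\sigma\in\Sigma$ it is $z\mapsto(z/|z|)^{m_\sigma}$ with $m_\sigma$ odd. Its values at places prime to $p\infty$ are $p$-adic units.

\subsection{Unitary groups.}\label{ss:groups}
Fix $n\ge1$ and a decomposition $n=a_w+b_w$ for each $w\in\Sigma_p$. Put $(a_\sigma,b_\sigma)=(a_w,b_w)$ for $\sigma\mid w$. We write $(a,b)$ when the place is clear. Let $V$ and $W$ be Hermitian spaces of dimension $n$ over $\KK$, with $V$ totally positive and $W$ of signature $(a_\sigma,b_\sigma)$. By Landherr's classification and weak approximation, they have Gram matrices
\[
 J_V=\diag(\mathsf v_1,\dots,\mathsf v_n),\qquad J_W=\diag(\mathsf w_1,\dots,\mathsf w_n)
\]
whose entries are units at $p$, with $\sigma(\mathsf w_j)>0$ exactly when $j\le a_\sigma$. Put $G=\U(V)$, $H=\U(W)$ and $\dd=J_V^{-1}J_W$. At a split place $v=w\bar w$ with $w$ chosen, we identify both $G(F_v)$ and $H(F_v)$ with $\GL_n(\KK_w)$. Above $p$ we choose $w\in\Sigma_p$. At a real place we embed both groups in $\GL_n(\CC)$ through $\sigma\in\Sigma$.

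Conjugation of matrix entries $g\mapsto\bar g$ preserves $G$ and $H$. On $G(F_v)=\GL_n(\KK_w)$ it is $g\mapsto J_V^{-1}\,\tp{g}^{-1}J_V$. For cusp forms on either group, put
\[
 f^\natural(g)=\overline{f(\bar g)},\qquad [f,f']=\la f,f'^\natural\ra=\int f(g)f'(\bar g)\,dg\,,
\]
where $\la\cdot,\cdot\ra$ is the Petersson product. The form $[\cdot,\cdot]$ is bilinear. It is unchanged if both arguments are multiplied by the same character of the determinant. By \cite[Chapter 4]{MVW}, $\natural$ preserves each isotypic component of the space of automorphic forms on $G$.

\subsection{Weights.}
Let $\pi$ be an irreducible automorphic representation of $G(\AA)$. We call it \emph{tempered} if all of its local components are. Let $L(s,\Pi)$ and $\epsilon(s,\Pi)$ be the standard $L$-function and $\epsilon$-factor of $\pi$ twisted by $\xi^{-n}$, as in \cite{Yam14}. At a split place, put $\Pi_w=\pi_v\otimes(\xi_w^{-n}\circ\det)$. The local factor there is $L(s,\Pi_w)L(s,\Pi_w^\vee)$. A superscript on $L$ lists omitted finite places; archimedean factors are always written separately.

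Let $\ell_{\sigma,1}\le\dots\le\ell_{\sigma,n}$ be the lowest weight of $\pi_\sigma$. A \emph{lowest weight vector} is fixed by the lower triangular unipotent subgroup of $\GL_n(\CC)$, at each $\sigma$. The half-integers
\[
 \kappa_{\sigma,j}=\ell_{\sigma,j}+j-\tfrac12(n+1+nm_\sigma)
\]
are the exponents of $\Pi$ at $\sigma$. With $\Gamma_\CC(s)=2(2\pi)^{-s}\Gamma(s)$, we have
\[
 L_\infty(\hf,\Pi)=\prod_{\sigma,j}\Gamma_\CC(|\kappa_{\sigma,j}|+\hf)\,.
\]
We say that $\pi$ \emph{has signature} $(a,b)$ if exactly $a_\sigma$ of the $\kappa_{\sigma,j}$ are negative, for each $\sigma$. Its \emph{weight} is then the tuple $\nu$ of integers $\nu_{\sigma,j}=\kappa_{\sigma,j}-j+a_\sigma+\frac12$. At each $\sigma$,
\[
 \nu_1\le\dots\le\nu_a\le0\le\nu_{a+1}\le\dots\le\nu_n\,.
\]
We write $|\nu|$ for the tuple $(|\nu_{\sigma,j}|)$ and use multi-index notation for powers. Let $E_\nu$ be the irreducible representation of $\prod_\sigma\GL_{a_\sigma}\times\GL_{b_\sigma}$ of lowest weight $\nu$, and put $D(\nu)=\dim\pi_\infty/\dim E_\nu$. In signature $(n,0)$, $D(\nu)=1$.

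\subsection{$P$-ordinary vectors.}
Let $w\in\Sigma_p$. Let $P=MN\subset\GL_n(\KK_w)$ be the lower triangular parabolic subgroup of type $(a,b)$. Its modulus character is $\delta_P(\diag(A,D))=|\det A|^{-b}|\det D|^a$. Put $N_0=N(\OO_w)$, with volume $1$, and $M^+=\{t\in M: tN_0t^{-1}\subset N_0\}$. This monoid acts on $\Pi_w^{N_0}$ by
\[
 t*f=\delta_P(t)^{-1/2}\int_{N_0}\Pi_w(ut)f\,du\,.
\]

\begin{definition}\label{def:ord}
Let $\pi$ be tempered of signature $(a,b)$. A \emph{refinement} of $\Pi_w$ is an $M^+$-stable subspace of $\Pi_w^{N_0}$ on which the action extends to an irreducible representation $\Pi_w^a\boxtimes\Pi_w^b$ of $M$. Let $\zeta_w$ be the central character of $\Pi_w^b$. The refinement is \emph{$P$-ordinary} if
\[
 \alpha_w=\zeta_w(p)\prod_{\sigma\mid w}\prod_{j>a}p^{\kappa_{\sigma,j}}
 =q_w^{b^2/2}\zeta_w(p)\prod_{\sigma\mid w}\prod_{j>a}p^{\nu_{\sigma,j}}
\]
is a $p$-adic unit. We call $\pi$ \emph{$P$-ordinary} if such a refinement is given for each $w\in\Sigma_p$. A \emph{$P$-ordinary vector} is a form in the $\pi$-isotypic space that is a lowest weight vector and lies in these refinements.
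\end{definition}

\begin{remark}
By Casselman's canonical lifting \cite[Section 4]{Cas95}, refinements correspond to irreducible subrepresentations of the normalized Jacquet module of $\Pi_w$. In particular $\gamma(s,\Pi_w)=\gamma(s,\Pi_w^a)\gamma(s,\Pi_w^b)$. The condition on $\alpha_w$ is the Panchishkin condition. It corresponds to the largest parabolic subgroup allowed in \cite{Mar24}. If $ab=0$, then $\Pi_w$ is its own refinement and the condition is automatic.
\end{remark}

\subsection{$p$-adic norms.}\label{ss:norms}
For an automorphic form $f$ on $G$, put
\[
 \|f\|=\sup_{g\in G(\AA_f^p)}|f(g)|_p\,,
\]
and similarly on $H$. By weak approximation at $p\infty$, a form is determined by its restriction to the $\AA_f^p$-points. On $H$, these points make up the prime-to-$p$ Hecke orbit of an ordinary CM point.

A form $f$ on $G$ is a polynomial function of its archimedean variable, so it extends to $\prod_\sigma\GL_n(\CC)\times G(\AA_f)$. Its \emph{avatar} is
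\[
 \widehat f(g)=f\bigl((\sigma(g_w))_{\sigma\mid w\in\Sigma_p},\,g\bigr),\qquad g\in G(\AA_f)\,.
\]
It is a continuous $\CC_p$-valued function on $G(F)\backslash G(\AA_f)$ and agrees with $f$ on $G(\AA_f^p)$. Since $G(F)G(\AA_f^p)$ is dense, $\sup|\widehat f|_p=\|f\|$.

\section{The Weil representation.}

\subsection{Local models.}\label{ss:models}
Let $\XX=\operatorname{Hom}_\KK(V,W)=M_n(\KK)$. Put $x^*=J_V^{-1}\,\tp{\bar x}\,J_W$. Give $\XX$ the Hermitian form $\tr(xx'^*)$ and the symplectic form $\la x,x'\ra=\tr_{\KK/F}(\delta\tr(xx'^*))$. The group $G\times H$ maps to $\U(\XX)$ by $x\mapsto hxg^{-1}$.

Let $\rho$ be the Heisenberg representation attached to $\psi$. Given a polarization $L\oplus L'$, it acts on functions on $L$ by
\[
 \rho(l)\phi(z)=\phi(z-l),\qquad\rho(l')\phi(z)=\psi(\la l',z\ra)\phi(z)\,.
\]
Globally we use $\XX=M_n(F)\oplus\delta M_n(F)$, and we put $\theta(\phi)=\sum_{x\in M_n(F)}\phi(x)$ for $\phi\in\Sw(M_n(\AA))$. The character $\xi$ determines a Weil representation $\omega$ of $\U(\XX)(\AA)$ on this space, for which $\theta$ is $\U(\XX)(F)$-invariant \cite{GR91,Kud94,HKS96}. We recall its standard local models, which also fix our normalization of $\xi$.

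Let $v=w\bar w$ be split. Then $\XX\otimes F_v=\XX_w\oplus\XX_{\bar w}$. We use the coordinate $x\in M_n(\KK_w)$ on $\XX_w$, and the coordinate $y=x'^*\in M_n(\KK_w)$ for $x'\in\XX_{\bar w}$. Then $\la x,y\ra=\delta\tr(xy)$, and $g\in G(F_v)$ acts by $g\cdot(x,y)=(xg^{-1},gy)$. The same description holds for $\XX\otimes_{F,\sigma}\CC$. Given $n=a+b$, let
\[
 L=M_{a\times n}\times M_{n\times b}
\]
be the Lagrangian consisting of the first $a$ rows of $x$ and the last $b$ columns of $y$. Let $L'$ be the complement given by the other coordinates.

At a split place, $\omega_v$ acts on $\Sw(L)$. At a real place, with $a=a_\sigma$, the finite vectors of $\omega_\sigma$ are the polynomials on $L=L_\sigma$ (the Fock model, see \cite{KV78,Pau98}). An element $u\in\U(\XX)(F_v)$ preserving $L$ and $L'$ acts by
\begin{align}
 \omega(u)\phi(z)&=\xi_w(\det u_w)\,|\det(u|L)|^{-1/2}\,\phi(u^{-1}z)\,,\label{eq:modelw}\\
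 \omega(u)Q(z)&=\sigma(\det u)^{m_\sigma/2}\det(u|L)^{-1/2}\,Q(u^{-1}z)\,,\label{eq:models}
\end{align}
respectively. The two half-integral powers in \eqref{eq:models} combine to integral powers of the determinants of $u$ on the two factors of $L$.

At a split place we call $\Sw(\XX_w)$, the case $a=n$, the \emph{standard model}. There
\begin{equation}\label{eq:std}
 \omega(g,h)\phi(x)=\xi_w(\det h/\det g)^n\,|\det g/\det h|^{n/2}\,\phi(h^{-1}xg)\,.
\end{equation}
We identify the other models with it by the Fourier transform in the last $b$ rows of $x$, with kernel $\psi_w(\tr xy)$ and self-dual measure. For $w\in\Sigma_p$, let $L_w$ be the Lagrangian with $a=a_w$, and put $L_p=\prod_wL_w$. Since $L_w\otimes_\sigma\CC=L_\sigma$ for $\sigma\mid w$, \emph{every polynomial in the Fock model is also a function on $L_p$}.

In the Fock model, the monomials are orthogonal. If $1$ is a unit vector, the squared norm of a monomial is the product of the following factors:
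\begin{equation}\label{eq:fock}
 \la x_{ji}^k,x_{ji}^k\ra=k!\,\bigl|2\pi\sigma(\delta\mathsf w_j/\mathsf v_i)\bigr|^{-k},\qquad
 \la y_{ij}^k,y_{ij}^k\ra=k!\,\bigl|2\pi\sigma(\delta\mathsf v_i/\mathsf w_j)\bigr|^{-k}.
\end{equation}

For $\phi^p\in\Sw(M_n(\AA_f^p))$, put $\|\phi^p\|=\sup|\phi^p|_p$. The group $\U(\XX)(\AA_f^p)$ preserves this norm. Indeed, by the explicit formulas of \cite{Kud94}, its operators and their inverses are finite sums whose coefficients are products of roots of unity, values of $\xi$ away from $p\infty$, and half-integral powers of primes other than $p$.

\subsection{The involution.}
For $\phi\in\Sw(M_n(\AA))$, let $\phi^\natural$ be its complex conjugate. Then
\begin{equation}\label{eq:natural}
 \theta(\phi^\natural)=\overline{\theta(\phi)},\qquad(\rho(x)\phi)^\natural=\rho(\bar x)\phi^\natural\quad(x\in\XX\otimes\AA)\,.
\end{equation}
By Schur's lemma, the second property determines each local component of $\natural$ up to a scalar.

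\begin{lemma}\label{lem:natural}
\leavevmode
\begin{enumerate}
\item[(i)] In the Fock model, $\natural$ is a nonzero multiple of complex conjugation of coefficients.
\item[(ii)] In the standard model at $w$, put $\widehat\phi(y)=\int\phi(x)\psi_w(\tr xy)\,dx$. There is a constant $c_w\ne0$ such that $\widehat{\phi^\natural}(y)=c_w\,\overline{\phi(J_W^{-1}\,\tp{y}\,J_V)}$.
\item[(iii)] For $(g,h)\in G(\AA)\times H(\AA)$, we have $(\omega(g,h)\phi)^\natural=\omega(\bar g,\bar h)\phi^\natural$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), the antilinear extension of $x\mapsto\bar x$ to $\XX\otimes_{F,\sigma}\CC$ conjugates the coordinates $x_{ji}$ and $y_{ij}$. The coordinate vectors act on polynomials by $-\partial/\partial z$ or by $\pm2\pi i\sigma(\delta)z$, for a coordinate $z$. These operators have real coefficients, which gives (i).

For (ii), note that $\la\bar x,\bar x'\ra=-\la x,x'\ra$. So the map $\Sw(\XX_w)\to\Sw(\XX_{\bar w})$ sending $\phi$ to $x'\mapsto\overline{\phi(\bar x')}$ has the second property in \eqref{eq:natural}. Finally $\bar x'=J_W^{-1}\,\tp{y}\,J_V$.

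For (iii), let $u\in\U(\XX)(\AA)$ and put $\bar u(x)=\overline{u(\bar x)}$. By Schur's lemma, $(\omega(u)\phi)^\natural=\beta(u)\omega(\bar u)\phi^\natural$ for a character $\beta$. Applying $\theta$ shows that $\beta$ is trivial on $\U(\XX)(F)$. As $\dim\XX\ne2$, the character $\beta$ factors through the determinant. By (ii) and \eqref{eq:modelw}, applied at both $w$ and $\bar w$, it is trivial at every split place, because $\xi_{\bar w}(\bar t)=\overline{\xi_w(t)}$. An automorphic character of $\U(1)$ that is trivial at all split places is trivial.
\end{proof}

\subsection{The Rallis inner product formula.}\label{ss:rallis}
For a form $f$ on $G$, put
\[
 \theta(\phi,f)(h)=\int_{G(F)\backslash G(\AA)}\theta(\omega(g,h)\phi)f(g)\,dg\,.
\]
Lemma \ref{lem:natural} (iii) gives
\begin{equation}\label{eq:thetanat}
 \theta(\phi,f)^\natural=\theta(\phi^\natural,f^\natural)\,.
\end{equation}

Fix a finite set $S$ of finite places of $F$ prime to $p$, containing those above $2$, and put $R=S\cup\{v\mid p\infty\}$. We require that for $v\notin R$, the extension $\KK/F$ and $\xi$ are unramified, $J_V$ and $J_W$ are in $\GL_n(\OO_v)$, and $M_n(\OO_{\KK,v})$ is self-dual for $\psi_v(\la\cdot,\cdot\ra)$. Let $\phi_0$ be a nonzero vector of $\bigotimes_{v\notin R}\omega_v$ fixed by these lattices. It is fixed by $K_0=\prod_{v\notin R}G(\OO_v)$ and by the analogous subgroup of $H$, and $\phi_0^\natural$ is a multiple of $\phi_0$.

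Let $S^{\rm ns}$ be the set of non-split places in $S$. We use the subscript ${\rm ns}$ for products over $S^{\rm ns}$. Choose a place $w$ above each split place of $S$. Let $S^{\rm sp}$ be the set of these places, and put $T=S^{\rm sp}\cup\Sigma_p$.

\begin{theorem}[Rallis inner product formula \cite{Ich04,Yam14}, see also \cite{GQT14}]\label{thm:rallis}
There is a constant $C\neq0$ with the following property. Let $\pi$ be tempered, and let $f,f'$ be $K_0$-fixed forms in the $\pi$-isotypic space. For $\phi,\phi'\in\bigotimes_{v\in R}\omega_v$, the lifts below are cuspidal, and
\[
 \la\theta(\phi\otimes\phi_0,f),\theta(\phi'\otimes\phi_0,f')\ra
 =C\,L^{S,p}(\hf,\Pi)\int_{G(F_R)}\la\omega(g)\phi,\phi'\ra\la\pi(g)f,f'\ra\,dg\,.
\]
The integral converges absolutely.
\end{theorem}

The references assume that the lifts of $\pi$ to the smaller members of the Witt tower of $W$ vanish. This holds here. Otherwise, at an unramified split place, the cuspidal support of $\pi_v$ would contain that of a unitary character of $\GL_{2k}$ for some $k\ge1$ \cite{Min08}, contradicting temperedness. They also take $f,f'$ in one irreducible subspace. The isotypic case follows by polarization.

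\part{Local integrals and the bilinear formula.}\label{part:two}

\section{Local integrals at split places.}

\subsection{Godement--Jacquet operators.}
Let $w$ be a split place and let $\pi$ be tempered. Put $d^\times x=|\det x|^{-n}dx$ with $dx$ self-dual. For $\phi$ in the standard model, consider the operator
\[
 Z(s,\phi)=\int_{\GL_n(\KK_w)}\phi(x)|\det x|^{s+\frac{n-1}2}\,\Pi_w(x)\,d^\times x\,.
\]
Its matrix coefficients are rational in $q_w^{-s}$, and converge absolutely for $\operatorname{Re}s>0$ because $\Pi_w$ is tempered. We write $\Pi_w(\phi)=Z(\hf,\phi)$. The functional equation of \cite{GJ72}, valid for any irreducible representation, is
\begin{equation}\label{eq:GJ}
 \gamma(s,\Pi_w)Z(s,\phi)=\int\widehat\phi(y)|\det y|^{1-s+\frac{n-1}2}\,\Pi_w(y^{-1})\,d^\times y\,.
\end{equation}
For tempered $\Pi_w$, the number $\gamma(\hf,\Pi_w)$ has complex absolute value $1$.

\begin{lemma}\label{lem:split}
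For $f,f'$ in the $\pi$-isotypic space,
\begin{enumerate}
\item[(i)] $\displaystyle\int_{\GL_n(\KK_w)}\la\omega(g)\phi,\phi'\ra\la\pi(g)f,f'\ra\,d^\times g=\la\Pi_w(\phi)f,\Pi_w(\phi')f'\ra$;
\item[(ii)] $\Pi_w(\phi^\natural)f^\natural=c_w\,\gamma(\hf,\Pi_w)^{-1}\,\Pi_w(\dd^{-1})\,(\Pi_w(\phi)f)^\natural$.
\end{enumerate}
\end{lemma}

\begin{proof}
Insert \eqref{eq:std} in the left side of (i) and substitute $x_1=xg$. We obtain
\[
 \iint\phi(x_1)|\det x_1|^{n/2}\,\overline{\phi'(x)}|\det x|^{n/2}\,\la\Pi_w(x_1)f,\Pi_w(x)f'\ra\,d^\times x_1\,d^\times x\,,
\]
which is the right side. The double integral converges absolutely. Indeed, the matrix coefficient is bounded by a multiple of Harish-Chandra's function $\Xi(x^{-1}x_1)$, and the average of $\Xi(x^{-1}kx_1)$ over $k\in\GL_n(\OO_w)$ is $\Xi(x)\Xi(x_1)$.

For (ii), apply \eqref{eq:GJ} to $\phi^\natural$ at $s=\frac12$. Use Lemma \ref{lem:natural} (ii) and substitute $y=J_V^{-1}\,\tp{x}\,J_W$. This gives
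\[
 \gamma(\hf,\Pi_w)\Pi_w(\phi^\natural)f^\natural=c_w\int\overline{\phi(x)}|\det x|^{n/2}\,\Pi_w(\dd^{-1})\Pi_w(J_V^{-1}\,\tp{x}^{-1}J_V)f^\natural\,d^\times x\,.
\]
Finally $\Pi_w(J_V^{-1}\,\tp{x}^{-1}J_V)f^\natural=(\Pi_w(x)f)^\natural$.
\end{proof}

For a compact open subgroup $U$ of $\GL_n(\KK_w)$, or of a product of such groups, put $\phi_U=\vol(U)^{-1}\mathbf 1_U$ in the standard model. Whenever $\phi_U$ is paired with a form, $U$ is taken small enough to fix the form and to lie in the kernel of $\xi\circ\det$. Then $\Pi_w(\phi_U)$ fixes that form.

\begin{corollary}\label{cor:split}
For any $\phi_w$, and any vector $\phi'$ of the Weil representation away from $w$,
\[
 \theta(\phi_w\otimes\phi',f)=\theta(\phi_U\otimes\phi',\Pi_w(\phi_w)f)\,.
\]
\end{corollary}

\begin{proof}
Enlarge $S$ if necessary. By Theorem \ref{thm:rallis} and Lemma \ref{lem:split} (i), the difference of the two sides has Petersson norm zero.
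\end{proof}

\begin{remark}\label{rem:equiv}
For any form $f$, tempered or not, $\theta(\phi_U\otimes\phi',f)$ does not depend on $U$. This is because the $U$-average of $\phi_{U'}$ is $\phi_U$ for $U'\subset U$. Moreover $\omega(h,h)\phi_U=\phi_{hUh^{-1}}$. So $f\mapsto\theta(\phi_U\otimes\phi',f)$ commutes with $\GL_n(\KK_w)$.
\end{remark}

\subsection{The Schwartz function at $p$.}
Let $w\in\Sigma_p$ and $q=q_w$. Consider the point
\[
 z_0=\Bigl(\begin{pmatrix}1_a&0\end{pmatrix},\begin{pmatrix}0\\1_b\end{pmatrix}\Bigr)\in L_w\,.
\]
For $m\ge1$, the stabilizer of $z_0\bmod p^m$ in $\GL_n(\OO_w)$ is the group $I_m$ of matrices congruent to an element of $N_0$ modulo $p^m$. Let $\phi_m\in\Sw(L_w)$ be the characteristic function of
\[
 \{(x,y):(x,p^my)\equiv z_0\bmod p^m\}\,.
\]

\begin{proposition}\label{prop:p}
Let $f$ lie in a refinement $\Pi_w^a\boxtimes\Pi_w^b$ of $\Pi_w$. Then $\gamma(s,\Pi_w^b)^{-1}$ is regular at $s=\frac12$, and for all large $m$,
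\[
 \vol(I_m)^{-1}\Pi_w(\phi_m)f=\bigl(q^{b^2/2}\zeta_w(p)\bigr)^m\,\gamma(\hf,\Pi_w^b)^{-1}f\,.
\]
\end{proposition}

\begin{proof}
Take $m$ so large that $I_m$ fixes $f$. Put $\eta_m(D)=\psi_w(-p^{-m}\tr D)$ for $D\in M_b(\OO_w)$, and $\eta_m(D)=0$ otherwise. By Fourier inversion, $\phi_m$ is given in the standard model by
\[
 \phi_m\begin{pmatrix}A&B\\C&D\end{pmatrix}=\eta_m(D)\quad\text{if }A\equiv1,\ B\equiv0\bmod p^m\text{ and }C\text{ is integral},
\]
and it vanishes elsewhere. On its support, write
\[
 x=\begin{pmatrix}1&0\\C'&1\end{pmatrix}\begin{pmatrix}A&0\\0&D'\end{pmatrix}\begin{pmatrix}1&B'\\0&1\end{pmatrix}.
\]
Then $B'$, $C'$ and $D'$ have the same ranges as $B$, $C$ and $D$. We also have $D'\equiv D\bmod p^m$, $|\det x|=|\det D'|$ and $dx=dA\,dB'\,dC'\,dD'$. The integrals over $A$ and $B'$ give $q^{-m(a^2+ab)}$. The integral over $C'$ gives $|\det D'|^{a/2}\,\diag(1,D')*f$. Hence, for $\operatorname{Re}s\gg0$,
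\[
 Z(s,\phi_m)f=q^{-m(a^2+ab)}\int_{\GL_b(\KK_w)}\eta_m(D)|\det D|^{s+\frac{b-1}2}\,\Pi_w^b(D)f\,d^\times D\,.
\]
The Fourier transform of $\eta_m$ is the characteristic function of $p^{-m}(1+p^mM_b(\OO_w))$, a set of multiplicative volume $q^{-mb^2}$. So \eqref{eq:GJ} for $\Pi_w^b$ gives
\[
 Z(s,\phi_m)f=q^{-m(a^2+ab+b^2)}\,q^{mb(\frac{b+1}2-s)}\,\zeta_w(p)^m\,\gamma(s,\Pi_w^b)^{-1}f\,.
\]
The left side is regular at $s=\frac12$, and $\vol(I_m)=q^{-m(a^2+ab+b^2)}$.
\end{proof}

In particular, the Euler factor of the introduction is finite and can be written
\begin{equation}\label{eq:Ep}
 E_p(\Pi)=\prod_{w\in\Sigma_p}\gamma(\hf,\Pi_w)\,\gamma(\hf,\Pi_w^b)^{-2}\,.
\end{equation}

\section{Local integrals at $\infty$.}
Let $\pi$ have signature $(a,b)$ and weight $\nu$. Fix $\sigma$ and drop it from the notation. Put $\lambda_i=-\nu_i$ for $i\le a$, $\lambda'_i=\nu_{n+1-i}$ for $i\le b$, and $\lambda_{a+1}=\lambda'_{b+1}=0$. Let $D_i(x)$ be the upper left $i\times i$ minor of $x$, and $D'_i(y)$ the lower right $i\times i$ minor of $y$. Following \cite{KV78}, put
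\[
 \Delta_\nu(x,y)=\prod_{i\le a}D_i(x)^{\lambda_i-\lambda_{i+1}}\prod_{i\le b}D'_i(y)^{\lambda'_i-\lambda'_{i+1}}\,.
\]
It has degree $|\nu_j|$ in the $j$-th row of $x$ for $j\le a$, and in the column of $y$ with index $j$ for $j>a$. By \eqref{eq:models}, $g\in G(F_\sigma)$ acts by
\[
 \omega(g)Q(z)=(\det g)^{e}\,Q(g^{-1}z),\qquad e=e_\sigma=\tfrac12(a-b-nm_\sigma)\,.
\]
The lowest weight of $\pi_\sigma$ is $(\nu_j-e)_j$. Let $v_0$ be a unit vector of that weight.

\begin{lemma}\label{lem:arch}
\leavevmode
\begin{enumerate}
\item[(i)] $\la\omega(g)\Delta_\nu,\Delta_\nu\ra/\la\Delta_\nu,\Delta_\nu\ra=\overline{\la\pi_\sigma(g)v_0,v_0\ra}=(\omega(g)\Delta_\nu)(z_0)$.
\item[(ii)] Up to a positive constant independent of $\nu$,
\[
 \la\Delta_\nu,\Delta_\nu\ra=\frac1{\dim E_\nu}\prod_{j=1}^n|\sigma(\delta)|^{-|\nu_j|}\,|\sigma(\mathsf w_j/\mathsf v_j)|^{\nu_j}\,\Gamma_\CC(|\kappa_j|+\hf)\,.
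\]
\item[(iii)] Under $H(F_\sigma)$, the vector $\Delta_\nu$ is killed by the nilradical of a Borel subalgebra independent of $\nu$. Its weight is $\nu$ plus a weight independent of $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
An upper triangular matrix $g$ with diagonal $(t_j)$ multiplies $\Delta_\nu$ by $\prod t_j^{e-\nu_j}$. So $\Delta_\nu$ is a highest weight vector in a copy of $\overline{\pi_\sigma}$. This gives the first equality in (i). The third function in (i) is $(\det g)^e$ times a product of upper left minors of $g$ and lower right minors of $g^{-1}$. Like the second, it is left invariant under lower unipotent matrices, right invariant under upper unipotent matrices, and equal to $\prod t_j^{e-\nu_j}$ on the torus. So the two agree.

For (ii), first give each monomial $\prod x_{ji}^{k_{ji}}$ the squared norm $\prod k_{ji}!$. By the formula of Hua and Faraut--Kor\'anyi \cite{FK90}, the $x$-factor of $\Delta_\nu$ then has squared norm
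\[
 \frac1{\dim V_\lambda}\prod_{i\le a}\frac{(\lambda_i+a-i)!}{(a-i)!}\,,
\]
where $V_\lambda$ is the representation of $\GL_a$ of highest weight $\lambda$. The same holds for the $y$-factor. We have $\lambda_i+a-i=|\kappa_i|-\frac12$ and $\lambda'_i+b-i=\kappa_{n+1-i}-\frac12$. Each monomial of $\Delta_\nu$ has degree $|\nu_j|$ in both the row and the column of index $j$. So the rescaling \eqref{eq:fock} gives (ii).

For (iii), the Lie algebra of the unipotent radical of one parabolic subgroup of type $(a,b)$ acts by the Laplacians $\sum_i\partial^2/\partial x_{ji}\partial y_{ij'}$ \cite{KV78}. They kill $\Delta_\nu$, which involves $x_{ji}$ only for $i\le a$ and $y_{ij'}$ only for $i>a$. The Levi subgroup acts by \eqref{eq:models}. Its lower unipotent matrices fix $\Delta_\nu$, and the weight is read off from the degrees.
\end{proof}

Put $r_{\sigma,j}=|\sigma(\delta\mathsf w_j/\mathsf v_j)|^{1/2}$ for $j\le a_\sigma$ and $r_{\sigma,j}=|\sigma(\delta\mathsf v_j/\mathsf w_j)|^{1/2}$ for $j>a_\sigma$. From now on $\Delta_\nu$ denotes the product over all $\sigma$. Our archimedean test vector is
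\[
 P_\nu=\dim\pi_\infty\cdot r^{|\nu|}\Delta_\nu\,.
\]

\section{Global formula.}
Let $f$ be a $K_0$-fixed lowest weight vector in the $\pi$-isotypic space. For $\phi\in\omega_{\rm ns}$, put
\[
 \Theta^0_\phi f=\theta(P_\nu\otimes\phi_U\otimes\phi\otimes\phi_0,f),\qquad U\subset\prod_{w\in T}\GL_n(\KK_w)\,.
\]
For $\pi$ tempered and $\phi,\phi'\in\omega_{\rm ns}$, define the local operator
\begin{equation}\label{eq:Z}
 Z=Z(\phi,\phi')=\prod_{w\in T}\Pi_w(\dd)\cdot\int_{G_{\rm ns}}\la\omega(g)\phi,\phi'^\natural\ra\,\pi(g)\,dg\,.
\end{equation}

\begin{proposition}\label{prop:bilinear}
There is a constant $C_1\ne0$ such that, for every tempered $\pi$ of signature $(a,b)$ and all $f,f',\phi,\phi'$ as above,
\[
 [\Theta^0_\phi f,\Theta^0_{\phi'}f']=C_1\,D(\nu)\,L_\infty(\hf,\Pi)\,L^{S,p}(\hf,\Pi)\prod_{w\in T}\gamma(\hf,\Pi_w)\cdot[Zf,f']\,.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:thetanat}, the left side is the Petersson product of $\Theta^0_\phi f$ with $\theta(P_\nu^\natural\otimes\phi_U^\natural\otimes\phi'^\natural\otimes\phi_0^\natural,f'^\natural)$. We apply Theorem \ref{thm:rallis} and integrate one place at a time. We ignore nonzero constants that are independent of $\pi$ and of the vectors.

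At $\infty$, Lemma \ref{lem:natural} (i) lets us replace $P_\nu^\natural$ by $P_\nu$. By Lemma \ref{lem:arch} (i) and Schur orthogonality, the integral multiplies $f$ by $\dim\pi_\infty\cdot r^{2|\nu|}\la\Delta_\nu,\Delta_\nu\ra$. By Lemma \ref{lem:arch} (ii), this is $D(\nu)L_\infty(\hf,\Pi)$.

At $w\in T$, Lemma \ref{lem:split} shows that the integral is
\[
 \la f,\Pi_w(\phi_U^\natural)f'^\natural\ra=\bar c_w\,\gamma(\hf,\Pi_w)\,\la\Pi_w(\dd)f,f'^\natural\ra\,,
\]
since $\gamma(\hf,\Pi_w)$ has absolute value $1$. The integral over $G_{\rm ns}$ is the one in \eqref{eq:Z}.
\end{proof}

\part{Square roots of $p$-adic $L$-functions.}\label{part:three}

\section{The theta measure.}

\subsection{Hilbert modular forms at ordinary CM points.}\label{ss:katz}
Let $e_1,e_2$ be an $F$-basis of $\KK$, and let $\mathfrak H$ be the upper half-plane. We view Hilbert modular forms for $\SL_2/F$ as functions of $(\tau,g)\in\mathfrak H^\Sigma\times\SL_2(\AA_f)$. This pair corresponds to the abelian variety, up to isogeny, with homology $Fe_1\oplus Fe_2$, Hodge filtration spanned by the vectors $e_1+\tau_\sigma e_2$, and level structure $g$. Let $B^u\subset\SL_2$ be the stabilizer of $e_2$. For $l\in\ZZ_{\ge0}^\Sigma$, let $\mathcal D^l$ be the iterated Maass--Shimura operator, normalized to have leading term $\prod_\sigma(\frac1{2\pi i}\partial/\partial\tau_\sigma)^{l_\sigma}$.

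Suppose that for each $v\mid p$, one of the two $\KK$-stable lines of $\KK\otimes_FF_v$ is chosen. Call it $L_v$, and call the other $L'_v$. Write $L_v=F_v(e_1+\tau_ve_2)$, and suppose that $\tau_\sigma=\sigma(\tau_v)$ lies in $\mathfrak H$ for all $\sigma\mid v$. Let $g_p\in\SL_2(F_p)$ send $e_1$ to $(e_1+\tau_ve_2)_v$ and $e_2$ into $\prod_vL'_v$. Then $(\tau,g_p)$ is a CM point with ordinary reduction. The rational Tate module of its formal group is $\prod_vL'_v=g_p(F_pe_2)$. So it is a point of the Igusa tower.

\begin{theorem}[Katz]\label{thm:katz}
There are CM periods $\Omega'\in(\CC^\times)^\Sigma$ and $\Omega_p\in(\CC_p^\times)^\Sigma$ with the following property. Let $f_i$ be finitely many holomorphic Hilbert modular forms of weights $k_i\in\ZZ^\Sigma$ and any levels, right invariant under $B^u(\OO_p)$. Write $f_i(\cdot,1)=\sum_\beta a(\beta,f_i)q^\beta$. Then for all $l_i\in\ZZ_{\ge0}^\Sigma$,
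\[
 \Bigl|\sum_i(\Omega_p/\Omega')^{k_i+2l_i}(\mathcal D^{l_i}f_i)(\tau,g_p)\Bigr|_p\le\sup_\beta\Bigl|\sum_i\beta^{l_i}a(\beta,f_i)\Bigr|_p\,.
\]
\end{theorem}

This combines the following results of \cite{Kat78}. Each $f_i$ has level $\Gamma_1(p^m)$ at $p$ for some $m$, so it defines a $p$-adic modular form (Sections 1.9--1.10). By the comparison of differential operators at CM points (Theorems 2.4.5 and 2.6.7, and Section 5.1), the sum on the left is the value at $(\tau,g_p)$ of the $p$-adic modular form whose coefficients appear on the right. The inequality is then the $q$-expansion principle. See \cite[Chapter 4]{Hid04} for general tame level.

\subsection{Boundedness of the theta functional.}
Let $Q$ be a monomial in the Fock model. Let $\deg Q$ be the tuple, indexed by $(\sigma,j)$, of its degrees in the $j$-th row of $x$ for $j\le a_\sigma$, and in the column of $y$ with index $j$ for $j>a_\sigma$.

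\begin{proposition}\label{prop:measure}
There are CM periods $\Omega'=(\Omega'_{\sigma,j})$ and $\Omega_p=(\Omega_{p,\sigma,j})$, and a real constant $C_2$, with the following property. For finitely many monomials $Q_i$ and functions $\phi_i\in\Sw(L_p)$, and any $\phi^p\in\Sw(M_n(\AA_f^p))$,
\[
 \Bigl|\sum_i(\Omega_p/\Omega')^{\deg Q_i}\,\theta(Q_i\otimes\phi_i\otimes\phi^p)\Bigr|_p\le C_2\,\|\phi^p\|\,\sup_{z\in L_p}\Bigl|\sum_iQ_i(z)\phi_i(z)\Bigr|_p\,.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to small support.} The matrix units decompose $\XX$ into $n^2$ orthogonal $\KK$-lines. Let $u\in\U(\XX)(F)$ preserve each line, and put $t=\det u$. Apply $u$ at all places. This changes neither $\theta$, nor $\deg Q_i$, nor $\|\phi^p\|$. By \eqref{eq:modelw} and \eqref{eq:models}, it replaces $\Psi=\sum Q_i\phi_i$ by $\varepsilon\cdot\Psi(u^{-1}z)$, where
\[
 \varepsilon^2=\prod_{w\in\Sigma_p}\xi_w(t)^2\prod_\sigma\sigma(t)^{m_\sigma}\cdot\prod_{w\in\Sigma_p}\Bigl(|\det(u|L_w)|\prod_{\sigma\mid w}\sigma(\det(u|L_w))\Bigr)^{-1}.
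\]
Each factor in the last product is a $p$-adic unit. Since $t\bar t=1$, the remaining part equals $\xi_p(t)\xi_\infty(t)=\prod_{w\nmid p\infty}\xi_w(t)^{-1}$, which is also a unit. So both sides of the inequality are unchanged.

By weak approximation in $\U(1)$, we can choose $u$ to contract every coordinate of $L_p$ as much as we like. It therefore suffices to treat functions $\phi_i$ supported in one fixed lattice.

\emph{Step 2: reduction to one line.} The three models and the functional $\theta$ are tensor products over the $n^2$ lines. A tensor product of functionals that are bounded for the sup norm is again bounded, as one sees by applying them one variable at a time. So it suffices to prove the inequality for the line in row $j$ and column $i$, with periods that do not depend on $i$.

This line is $\KK$, with $c=\mathsf v_i^{-1}$ times the symplectic form $\tr_{\KK/F}(\delta\mathsf w_jx\bar x')$. Note that $c$ is totally positive and a unit at $p$. Put $e_1=1$, and choose $e_2\in\delta F$ with $\la e_2,e_1\ra=1$ for the unscaled form. We apply Section \ref{ss:katz} to the lines cut out by $L_p$, and we use the coordinate $z$ along $e_1+\tau e_2$ both at $p$ and at $\infty$.

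In the Schr\"odinger model on $Fe_1$, the vector $e_1+\tau_\sigma e_2$ acts by $-(d/dx-2\pi i\sigma(c)\tau_\sigma x)$. In the Fock model it acts by $-d/dz$. So the polynomial $1$ corresponds to the Gaussian $\exp(\pi i\sigma(c)\tau_\sigma x^2)$, and in particular $\tau_\sigma\in\mathfrak H$. The monomial $z^k$ corresponds to this Gaussian times the \emph{monic} Hermite polynomial $h_k(x)$ attached to it. The point $(\tau,g_p)$ does not depend on $c$. We take for $\Omega'_{\sigma,j}$ and $\Omega_{p,\sigma,j}$ its periods in Theorem \ref{thm:katz}.

\emph{Step 3: theta series.} For $\Phi\in\Sw(\AA_f)$, $k\in\ZZ_{\ge0}^\Sigma$, $\tau'\in\mathfrak H^\Sigma$, and $g$ in the double cover of $\SL_2(\AA_f)$, put
\[
 \vartheta_k(\Phi)(\tau',g)=\sum_{x\in F}(\omega(g)\Phi)(x)\,h_k(x)\exp\bigl(\pi i\tr(c\tau'x^2)\bigr)\,,
\]
with $h_k$ attached to $\tau'$. Write $k=k_0+2l$ with $k_0\in\{0,1\}^\Sigma$. Then $\vartheta_{k_0}(\Phi)$ is a holomorphic theta series of weight $k_0+\frac12$, and
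\[
 \vartheta_k(\Phi)=(c/2)^{-l}\,\mathcal D^l\vartheta_{k_0}(\Phi)\,.
\]
Fix a lift of $g_p$ to the double cover. Up to a constant, the isomorphism from the model on $L_p$ to the model on $F_pe_1$ is $\phi\mapsto\omega(g_p)(\phi\circ g_p)$. So, up to a constant, the sum to be bounded is
\[
 Y=\sum_s(\Omega_p/\Omega')^{k_s+\frac12}\,\vartheta_{k_s}(\Phi_s)(\tau,g_p),\qquad\Phi_s=(\phi_s\circ g_p)\otimes\phi^p\,,
\]
with one fixed choice of the square root. By Step 1, we may assume that each $\phi_s\circ g_p$ is supported in $\OO_p$. Then $\Phi_s$ is fixed by $B^u(\OO_p)$, which acts by multiplication by $\psi(\pm cbx^2/2)$ with $b\in\OO_p$.

\emph{Step 4: squaring.} For holomorphic forms $f,f'$ of positive weights, the product $\mathcal D^lf\cdot\mathcal D^{l'}f'$ is a linear combination of the forms $\mathcal D^{l+l'-r}[f,f']_r$, where $[f,f']_r$ is the Rankin--Cohen bracket, see \cite{Zag94}. This is a polynomial identity in the variables $1/\operatorname{Im}\tau'_\sigma$. Its constant term is the same identity with $\mathcal D$ replaced by $q\,d/dq$. In our case, the brackets are holomorphic of integral weight and invariant under $B^u(\OO_p)$.

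Hence $Y^2$ is a sum of the kind bounded in Theorem \ref{thm:katz}, and the corresponding $q$-expansion is
\[
 \Bigl(\sum_{x\in F}\sum_s\Phi_s(x)\,x^{k_s}\,q^{cx^2/2}\Bigr)^2.
\]
Its coefficients are bounded by the square of $\|\phi^p\|\sup_z|\sum_sz^{k_s}\phi_s(z)|_p$. This proves the proposition.
\end{proof}

\section{The $p$-adic theta lift.}
Put $\Omega_{\sigma,j}=r_{\sigma,j}\Omega'_{\sigma,j}$, an algebraic multiple of the CM period. For a $P$-ordinary vector $f$ of weight $\nu$ and $\phi^p\in\Sw(M_n(\AA_f^p))$, put
\begin{equation}\label{eq:Theta}
 \Theta(\phi^p,f)=(\Omega_p/\Omega)^{|\nu|}\prod_{w\in\Sigma_p}\gamma(\hf,\Pi_w^b)^{-1}\cdot\theta(P_\nu\otimes\phi_{U}\otimes\phi^p,f),\qquad U\subset G(F_p)\,.
\end{equation}

\begin{proposition}\label{prop:bounded}
Fix $\phi^p$ and a compact open subgroup $K^p\subset G(\AA_f^p)$. There is a constant $C_3$ such that
\[
 \Bigl\|\sum_i\Theta(\phi^p,f_i)\Bigr\|\le C_3\Bigl\|\sum_if_i\Bigr\|
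\]
for every finite family of $K^p$-fixed $P$-ordinary vectors $f_i$. They may belong to different representations, weights and levels at $p$.
\end{proposition}

\begin{proof}
We may shrink $K^p$ so that it fixes $\phi^p$. Write $\phi_m$, $I_m$ and $z_0$ for the products over $w\in\Sigma_p$. Let $f_i$ belong to $\pi_i$, of weight $\nu_i$, and let $\alpha_i$ be the product of its units $\alpha_w$. Let $n_i$ be the total degree of $\Delta_{\nu_i}$ in $y$. By Corollary \ref{cor:split} and Proposition \ref{prop:p}, for all large $m$,
\begin{equation}\label{eq:levelm}
 \Theta(\phi^p,f_i)=(\Omega_p/\Omega')^{|\nu_i|}\,\alpha_i^{-m}p^{mn_i}\,\frac{\dim\pi_{i,\infty}}{\vol(I_m)}\;\theta(\Delta_{\nu_i}\otimes\phi_m\otimes\phi^p,f_i)\,.
\end{equation}

Choose representatives $g_s\in G(\AA_f^p)$ for the finite set $G(F)\backslash G(\AA_f)/G(\OO_p)K^p$. The integral of a right $K^p$-invariant function over $G(F)\backslash G(\AA)$ is a linear combination, with fixed coefficients $c_s$, of its integrals over the sets $g_sG(F_\infty)G(\OO_p)$. We give $G(F_\infty)$ volume $1$. For $k\in G(\OO_p)$, define the polynomial
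\[
 Q_{i,s,k}=\dim\pi_{i,\infty}\int_{G(F_\infty)}f_i(g\,k\,g_s)\,\omega(g)\Delta_{\nu_i}\,dg\,.
\]
All its monomials have degree $|\nu_i|$. As $k$ varies, these polynomials run through a finite set, which does not depend on $m$. By Lemma \ref{lem:arch} (i) and Schur orthogonality,
\[
 Q_{i,s,k}(gz_0)=(\det g)^e\,f_i(g\,k\,g_s)
\]
for $g\in G(F_\infty)$. By Zariski density, this holds for all $g\in\prod_\sigma\GL_n(\CC)$. Taking $g=(\sigma(k))_\sigma$ and viewing $Q_{i,s,k}$ as a function on $L_p$, we get
\begin{equation}\label{eq:Qavatar}
 Q_{i,s,k}(kz_0)=\prod_\sigma\sigma(\det k)^{e_\sigma}\cdot\widehat f_i(kg_s)\,.
\end{equation}

Now let $h\in H(\AA_f^p)$. For $m$ large, $I_m$ fixes $\phi_m$ and all the $f_i$. So \eqref{eq:levelm} gives
\[
 \sum_i\Theta(\phi^p,f_i)(h)=\sum_sc_s\sum_i\sum_{k\in G(\OO_p)/I_m}(\Omega_p/\Omega')^{|\nu_i|}\,\theta\bigl(\alpha_i^{-m}p^{mn_i}Q_{i,s,k}\otimes\omega(k)\phi_m\otimes\omega(g_s,h)\phi^p\bigr).
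\]
By Proposition \ref{prop:measure}, its absolute value is at most $C_2\|\phi^p\|\max_s|c_s|_p\sup|\Psi_{s,m}|_p$, where
\[
 \Psi_{s,m}(x,y)=\sum_{k\in G(\OO_p)/I_m}(\omega(k)\phi_m)(x,y)\sum_i\alpha_i^{-m}\,Q_{i,s,k}(x,p^my)\,.
\]

The function $\omega(k)\phi_m$ is a root of unity times the characteristic function of the set where $(x,p^my)\equiv kz_0\bmod p^m$. These sets are disjoint for distinct cosets $kI_m$. On each of them, $Q_{i,s,k}(x,p^my)=Q_{i,s,k}(kz_0)+O(p^m)$, uniformly in $k$ and $m$.

Let $m$ tend to infinity through factorials. Since each $\alpha_i$ is a unit, $\alpha_i^{-m}\to1$. By \eqref{eq:Qavatar} and Section \ref{ss:norms},
\[
 \limsup_m\ \sup|\Psi_{s,m}|_p\le\sup\Bigl|\sum_i\widehat f_i\Bigr|_p=\Bigl\|\sum_if_i\Bigr\|\,.
\]
So we may take $C_3=C_2\|\phi^p\|\max_s|c_s|_p$.
\end{proof}

\section{Main results.}\label{sec:main}

\subsection{The square root on $P$-ordinary forms.}
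Fix a compact open subgroup $K^p=K_{\rm ns}\times U_S\times K_0$ of $G(\AA_f^p)$, with $U_S\subset\prod_{w\in S^{\rm sp}}\GL_n(\KK_w)$. For $\phi\in\omega_{\rm ns}$ and a $P$-ordinary vector $f$ fixed by $K^p$, put
\[
 \Theta_\phi f=C_1^{-1/2}\,(\Omega_p/\Omega)^{|\nu|}\prod_{w\in\Sigma_p}\gamma(\hf,\Pi_w^b)^{-1}\cdot\Theta^0_\phi f\,.
\]
Put $\gamma_S(\Pi)=\prod_{w\in S^{\rm sp}}\gamma(\hf,\Pi_w)$, and define the modified central value
\[
 \mathcal L(\pi)=(\Omega_p/\Omega)^{2|\nu|}\,D(\nu)\,L_\infty(\hf,\Pi)\,E_p(\Pi)\,\gamma_S(\Pi)\,L^{S,p}(\hf,\Pi)\,.
\]

\begin{theorem}\label{thm:A}
The rule $f\mapsto\Theta_\phi f$ extends to a linear map from the span of all $K^p$-fixed $P$-ordinary vectors to the cusp forms on $H$, and this map is bounded for the norms of Section \ref{ss:norms}. If $f$ and $f'$ are $P$-ordinary vectors for the same $\pi$ and the same refinements, then
\[
 [\Theta_\phi f,\Theta_{\phi'}f']=\mathcal L(\pi)\,[Z(\phi,\phi')f,f']\,.
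\]
\end{theorem}

\begin{proof}
The first assertion is Proposition \ref{prop:bounded} for $\phi^p=\phi_{U}\otimes\phi\otimes\phi_0$, with a fixed small $U\subset U_S$. The inequality there also shows that the extension is well defined. The second assertion follows from Proposition \ref{prop:bilinear} and \eqref{eq:Ep}.
\end{proof}

\begin{remark}
By continuity, $\Theta_\phi$ extends to the completion of this span. It therefore sends a $p$-adic family $f_x$ in that completion to a $p$-adic family on $H$. If the latter is written $t(x)F_x$, for a chosen family $F_x$ on $H$, then
\[
 t(x)^2\,[F_x,F_x]=\mathcal L(\pi_x)\,[Zf_x,f_x]
\]
at classical points. So $t$ is a square root of the central value divided by the ratio of Petersson products on $H$ and $G$. We do not compare this period with the one of \cite{EHLS,Mar24}. In the next two subsections, the ratio is constant or cancels.
\end{remark}

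\subsection{Anticyclotomic square roots.}
Let $\Gamma\cong\ZZ_p^{[F:\QQ]}$ be the maximal torsion-free pro-$p$ quotient of $\U(1)(F)\backslash\U(1)(\AA_f)$. By class field theory, it is the Galois group of the anticyclotomic $\ZZ_p^{[F:\QQ]}$-extension of $\KK$.

Let $\chi$ be an automorphic character of $\U(1)$ whose avatar $\widehat\chi$ factors through $\Gamma$. Write $\chi_\sigma(t)=\sigma(t)^{k_\sigma}$, and call $k$ the weight of $\chi$. Since $\Gamma$ is torsion-free and pro-$p$, the character $\chi$ is trivial at finite non-split places and unramified at split places prime to $p$. We write $\pi\otimes\chi$ for the twist by $\chi\circ\det$. Its exponents are $\kappa_{\sigma,j}+k_\sigma$.

We call $\chi$ \emph{critical} for $\pi$ if $\pi\otimes\chi$ has the same signature as $\pi$. All finite order characters of $\Gamma$ are critical. Twisting by a critical character preserves $P$-ordinary refinements, and it does not change $D(\nu)$.

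\begin{hypothesis}[Multiplicity one]\label{hyp:mult}
A cuspidal representation of $G$ or $H$ that is tempered at almost all split places occurs with multiplicity one.
\end{hypothesis}

This is part of the endoscopic classification for generic parameters \cite{Mok15,KMSW}, and it is the only part of that theory that we use.

\begin{theorem}\label{thm:B}
Let $\pi$ be a $P$-ordinary tempered representation of $G$ with $\epsilon(\hf,\Pi)=1$. Assume Hypothesis \ref{hyp:mult}. There are a measure $\mu_\pi\in\OO_{\CC_p}[[\Gamma]]$ and a constant $\Omega_\pi\in\CC^\times$ such that, for every critical character $\chi$ of weight $k$,
\[
 \Bigl(\int_\Gamma\widehat\chi\,d\mu_\pi\Bigr)^2=\Bigl(\frac{\Omega_p^{\rm ac}}{\Omega^{\rm ac}}\Bigr)^{2k}L_\infty(\hf,\Pi\otimes\chi)\,E_p(\Pi\otimes\chi)\,\frac{L^p(\hf,\Pi\otimes\chi)}{\Omega_\pi}\,.
\]
Here $\Omega^{\rm ac}_{p,\sigma}=\prod_{j>a_\sigma}\Omega_{p,\sigma,j}/\prod_{j\le a_\sigma}\Omega_{p,\sigma,j}$, and $\Omega^{\rm ac}_\sigma$ is $\sigma(\det\dd)^{1/2}$ times the same expression in $\Omega$.
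\end{theorem}

\begin{proof}
\emph{Step 1: choice of $W$.} We use the theta dichotomy of \cite{HKS96,Pau98,GI14}. For each non-split place $v$, exactly one Hermitian space $W_v$ of dimension $n$ receives a nonzero theta lift of $\pi_v$. These spaces come from a global space $W$ exactly when $\epsilon(\hf,\Pi)=1$. We take this $W$. By Lemma \ref{lem:arch} (i), its signature is $(a,b)$.

Choose $S$ so that $\pi$ is unramified outside $R$. Let $\pi^\circ$ be the space of $K_0$-fixed lowest weight vectors in $\pi$. At a finite place, the local integral of Theorem \ref{thm:rallis} is not identically zero when the local lift is nonzero \cite{HKS96,Yam14}. By Hypothesis \ref{hyp:mult}, $\natural$ preserves $\pi^\circ$, so $[\cdot,\cdot]$ is nondegenerate on it. We can therefore fix $\phi_1,\phi_2\in\omega_{\rm ns}$ and $f_1,f_2\in\pi^\circ$ with $[Z(\phi_1,\phi_2)f_1,f_2]\ne0$.

If $L^{S,p}(\hf,\Pi\otimes\chi)=0$ for all critical $\chi$, we take $\mu_\pi=0$. Assume from now on that this is not the case.

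\emph{Step 2: the lifts are proportional.} For critical $\chi$, consider the bilinear map on $\omega_{\rm ns}\times\pi^\circ$ given by
\[
 B_\chi(\phi,f)=\Theta^0_\phi(f\otimes\chi)\otimes\chi^{-1}\,.
\]
If $B_\chi\ne0$, then the global lift of $\pi\otimes\chi$ is cuspidal and nonzero. By Howe duality \cite{KV78,Min08,GT16}, it is isomorphic to the tensor product of the local lifts. Moreover the lifting map is a tensor product of local equivariant maps, each unique up to a scalar.

After twisting back by $\chi^{-1}$, the local lifts do not depend on $\chi$. Neither do the local components of $B_\chi$, up to scalars:
\begin{itemize}
\item At a finite non-split place, $\chi_v=1$.
\item At $w\in T$, the local lift is $\pi_v$, and the local map is $\GL_n(\KK_w)$-equivariant by Remark \ref{rem:equiv}.
\item At the other split places, the local lift is again $\pi_v$ by Corollary \ref{cor:split}, and the image is the spherical line.
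\item At a real place, Lemma \ref{lem:arch} (iii) shows that the image is the extreme weight line of an irreducible highest weight module. Its weight does not depend on $k$.
\end{itemize}
By Hypothesis \ref{hyp:mult}, all the $B_\chi$ take values in one irreducible space of cusp forms. Hence $B_\chi=c(\chi)B$ for a fixed $B$ and scalars $c(\chi)$.

Apply Proposition \ref{prop:bilinear} to $f_1\otimes\chi$ and $f_2\otimes\chi$. Since some central value is nonzero, $[B(\phi_1,f_1),B(\phi_2,f_2)]\ne0$. We obtain
\begin{equation}\label{eq:csquare}
 c(\chi)^2=C_4\,L_\infty(\hf,\Pi\otimes\chi)\,L^{S,p}(\hf,\Pi\otimes\chi)\prod_{w\in T}\gamma(\hf,\Pi_w\otimes\chi_w)\,\chi_w(\det\dd)\,,
\end{equation}
with $C_4\ne0$ independent of $\chi$.

\emph{Step 3: boundedness.} We say that a function of critical characters \emph{is a measure} if it is of the form $\chi\mapsto\int\widehat\chi\,d\mu$ for a bounded measure $\mu$ on $\Gamma$. We claim that
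\[
 t(\chi)=(\Omega_p/\Omega)^{|\nu+k|}\,c(\chi)\prod_{w\in\Sigma_p}\gamma(\hf,\Pi_w^b\otimes\chi_w)^{-1}\prod_{w\in S^{\rm sp}}L(\hf,\Pi_w\otimes\chi_w)
\]
is a measure. Let $t_0(\chi)$ denote the same expression without the last product.

Let $f\in\pi^\circ$ be a $P$-ordinary vector. For finitely many scalars $b_\chi$, we have
\[
 \Bigl\|\sum b_\chi\,f\otimes\chi\Bigr\|\le\|f\|\,\sup_\Gamma\Bigl|\sum b_\chi\widehat\chi\Bigr|_p\,.
\]
The forms $f\otimes\chi$ have a common tame level, and the characters $\widehat\chi$ span a dense subspace of the continuous functions on $\Gamma$. So by Proposition \ref{prop:bounded}, the function $\chi\mapsto\Theta(\phi^p,f\otimes\chi)(h)$ is a measure, for all $\phi^p$ and $h\in H(\AA_f^p)$. We may divide it by $\widehat\chi(\det h)$, which is given by a Dirac measure. Take $\phi^p=\bigotimes_{w\in S^{\rm sp}}\phi_w\otimes\phi\otimes\phi_0$. By Corollary \ref{cor:split}, we find that
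\begin{equation}\label{eq:coords}
 \chi\mapsto t_0(\chi)\,B\Bigl(\phi,\prod_{w\in S^{\rm sp}}(\Pi_w\otimes\chi_w)(\phi_w)f\Bigr)(h)
\end{equation}
is a measure.

Take $f$ to be a pure tensor. Choose $\phi$ and the component of $f$ at $S^{\rm ns}$ so that $B$ induces a nonzero map on $\bigotimes_{w\in T}\Pi_w$. This map is equivariant, hence injective. As $\chi$ varies, the vectors $(\Pi_w\otimes\chi_w)(\phi_w)f_w$ stay in a fixed finite-dimensional space. Evaluations at points $h$ separate forms on $H$. So, taking finite linear combinations of the measures \eqref{eq:coords}, we see that
\[
 \chi\mapsto t_0(\chi)\prod_{w\in S^{\rm sp}}\ell_w\bigl((\Pi_w\otimes\chi_w)(\phi_w)f_w\bigr)
\]
is a measure for all $\phi_w$, all $f_w\in\Pi_w$ and all $\ell_w\in\Pi_w^\vee$. By \cite{GJ72}, $L(s,\Pi_w)$ is a finite sum of functions $\ell_w(Z(s,\phi_w)f_w)$. Since $\chi_w$ is unramified, twisting by it only shifts $s$. The claim follows.

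\emph{Step 4: the square.} For $w\in S^{\rm sp}$, we have
\[
 \gamma(\hf,\Pi_w\otimes\chi_w)\,L(\hf,\Pi_w\otimes\chi_w)^2=\epsilon(\hf,\Pi_w\otimes\chi_w)\,L(\hf,\Pi_w\otimes\chi_w)\,L(\hf,\Pi_w^\vee\otimes\chi_w^{-1})\,.
\]
The $\epsilon$-factor is a constant times the value of $\chi_w$ at a fixed element. The $L$-factors at $S^{\rm ns}$ are nonzero constants. Also, $\prod_{w\in\Sigma_p}\chi_w(\det\dd)$ is $\prod_\sigma\sigma(\det\dd)^{-k_\sigma}$ times the value of $\widehat\chi$ at a fixed element. Finally, $|\nu_j+k|-|\nu_j|$ is $-k$ for $j\le a$ and $k$ for $j>a$.

Combining these facts with \eqref{eq:csquare} and \eqref{eq:Ep}, we get
\[
 t(\chi)^2=C_5\,\widehat\chi(\gamma_0)\,(\Omega_p^{\rm ac}/\Omega^{\rm ac})^{2k}\,L_\infty(\hf,\Pi\otimes\chi)\,E_p(\Pi\otimes\chi)\,L^p(\hf,\Pi\otimes\chi)
\]
for some $C_5\ne0$ and $\gamma_0\in\Gamma$. Since $p$ is odd, $\gamma_0$ is a square in $\Gamma$. Translate the measure $t$ by $\gamma_0^{-1/2}$ and scale it to be integral. This gives $\mu_\pi$.
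\end{proof}

\begin{corollary}
In the situation of Theorem \ref{thm:B}, let $\mathcal L_p$ be a bounded measure on $\Gamma$ whose values at finite order characters $\chi$ are a fixed multiple of $E_p(\Pi\otimes\chi)L^p(\hf,\Pi\otimes\chi)$. Then $\mathcal L_p$ is a square in $\OO_{\CC_p}[[\Gamma]][1/p]$. If $\mathcal L_p\neq0$, its order of vanishing at every continuous character of $\Gamma$ is even.
\end{corollary}

\begin{proof}
A bounded measure is determined by its values at finite order characters. So $\mathcal L_p$ is a constant multiple of $\mu_\pi^2$.
\end{proof}

\subsection{Square roots over completed cohomology.}
Now take $(a_w,b_w)=(n,0)$ for all $w$, and $W=V$. Thus $H=G$ and $\dd=1$. Fix $\phi\in\omega_{\rm ns}$. Assume that $\phi$ is fixed by $K_{\rm ns}\times K_{\rm ns}$, and that $K_{\rm ns}$ is stable under $g\mapsto\bar g$. The \emph{completed cohomology} $\widehat S(K^p)$ is the Banach space of continuous functions $G(F)\backslash G(\AA_f)/K^p\to\CC_p$.

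Let $\pi$ be tempered of signature $(n,0)$, with nonzero vectors fixed by $K_{\rm ns}\times K_0$. Let $\mathcal M(\pi)$ be the space of all lowest weight vectors of the same weight as $\pi$ that are fixed by $K_{\rm ns}\times K_0$ and have the Satake parameters of $\pi$ at the split places outside $R$. We say that $\pi$ is \emph{isolated} if $\mathcal M(\pi)$ is irreducible under $\prod_{w\in T}\GL_n(\KK_w)$. In that case $Z(\phi,\phi)$ acts on $\mathcal M(\pi)$ by a scalar $z(\pi)$, which depends only on $\pi_{\rm ns}$. If $S^{\rm ns}$ is empty, we take $\phi=1$, and then $z(\pi)=1$.

Let $\mathcal X$ be a connected normal affinoid space over $\CC_p$. By a \emph{family} over $\mathcal X$, we mean a continuous function
\[
 \mathbf f:G(F)\backslash G(\AA_f)/K^p\to\OO(\mathcal X)
\]
with a Zariski dense set of classical points. A point $x$ is \emph{classical} if $\mathbf f_x$ is the avatar of a nonzero vector of $\mathcal M(\pi_x)$, for an isolated $\pi_x$. The definition imposes nothing at $p$. It allows Hida families that are ordinary for any parabolic subgroup, with any type, as well as Coleman families.

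\begin{theorem}\label{thm:C}
\leavevmode
\begin{enumerate}
\item[(i)] The map $\Theta_\phi$ extends to a bounded $G(F_p)$-equivariant endomorphism of $\widehat S(K^p)$.
\item[(ii)] If $\pi$ is isolated, then $\Theta_\phi$ acts on the $K^p$-fixed vectors of $\mathcal M(\pi)$ by a scalar $t(\pi)$, and
\[
 t(\pi)^2=z(\pi)\,\mathcal L(\pi)\,.
\]
\item[(iii)] For every family $\mathbf f$ over $\mathcal X$, there is a function $t\in\OO(\mathcal X)$ with $t(x)=t(\pi_x)$ at all classical points. It is bounded by the operator norm of $\Theta_\phi$.
\end{enumerate}
\end{theorem}

\begin{proof}
Here $b=0$, so $\vol(I_m)^{-1}\phi_m=\phi_{I_m}$ and $\alpha_w=1$. Thus \eqref{eq:levelm} holds by Remark \ref{rem:equiv} alone, and the proof of Proposition \ref{prop:bounded} does not use temperedness. So $\Theta_\phi$ is defined and bounded on the span of all $K^p$-fixed lowest weight vectors of signature $(n,0)$. It preserves the level, by Remark \ref{rem:equiv} and our assumption on $\phi$. By \eqref{eq:models} and the proof of Lemma \ref{lem:arch} (iii), it preserves the lowest weight vectors of each weight.

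The avatars of the forms of weight $\nu=0$ are the functions that transform by $\prod_\sigma\sigma(\det k)^{-e_\sigma}$ under some open subgroup of $G(\OO_p)$. They are dense in $\widehat S(K^p)$. On them, the action of $G(F_p)$ is the smooth action twisted by a character. So (i) follows from Remark \ref{rem:equiv} by continuity.

By Corollary \ref{cor:split} and Remark \ref{rem:equiv}, $\Theta^0_\phi$ preserves Satake parameters at split places. So it is an equivariant endomorphism of $\mathcal M(\pi)$, and it is a scalar by Schur's lemma. The involution $\natural$ preserves $\mathcal M(\pi)$, so $[\cdot,\cdot]$ is nondegenerate on it. Now (ii) follows from Proposition \ref{prop:bilinear}.

For (iii), extend $\Theta_\phi$ linearly to $\widehat S(K^p)\widehat\otimes\OO(\mathcal X)$. By (ii), the identity
\[
 (\Theta_\phi\mathbf f)(g)\,\mathbf f(g')=(\Theta_\phi\mathbf f)(g')\,\mathbf f(g)
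\]
holds at all classical points, hence on $\mathcal X$. So $\Theta_\phi\mathbf f=t\,\mathbf f$ for some $t$ in the fraction field of $\OO(\mathcal X)$. Choose $g$ with $\mathbf f(g)\ne0$. Then
\[
 t^l\,\mathbf f(g)=(\Theta_\phi^l\mathbf f)(g)\in\OO(\mathcal X)\qquad\text{for all }l\ge0\,.
\]
Since $\OO(\mathcal X)$ is noetherian, $t$ is integral over it. By normality, $t\in\OO(\mathcal X)$. At each point where $\mathbf f_x\ne0$, the value $t(x)$ is the eigenvalue of $\Theta_\phi$ on $\mathbf f_x$. This gives the interpolation property. It also gives the bound at those points, and hence everywhere by density.
\end{proof}

\end{document}
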